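\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Simultaneous twists of positive rank]{Simultaneous twists of positive rank and rational points on Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G05; Secondary 14G05, 11G40}

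\begin{abstract}
We show that any five elliptic curves over $\Q$ have infinitely many simultaneous quadratic twists of positive rank, so that the Kummer variety of their product has a Zariski dense set of rational points. The same holds for cubic twists of five curves, and for quartic or sextic twists of seven. The twisting parameter can be prescribed at any finite set of primes. These results assume that elliptic curves over $\Q$ have finite Tate-Shafarevich groups. Without that assumption we obtain a simultaneous vanishing theorem for central $L$-values.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kummer varieties of products: a first result}
Let $E_1,\dots,E_n$ be elliptic curves over $\Q$, and let
\[
X = (E_1\times\cdots\times E_n)/\{\pm1\}
\]
be the Kummer variety of their product. For each $D\in\Q^\times$, the product of the quadratic twists $E_i^{(D)}$ is a double cover of $X$. Hence $X(\Q)$ is Zariski dense as soon as a single $D$ gives all $n$ twists positive rank.

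For $n=2$ the variety $X$ is birational to an elliptic $K3$ surface. Kuwata and Wang used this to find infinitely many such $D$, unless the two $j$-invariants are both $0$ or both $1728$~\cite{KW}. For three arbitrary curves over $\Q$ no parametric construction is known. We settle the cases $n=3,4,5$ under a standard conjecture.

\begin{theorem}
\label{T:sample}
Assume that every elliptic curve over $\Q$ has finite Tate-Shafarevich group. Let $E_1,\dots,E_n$ be elliptic curves over $\Q$, with $n\le5$. Then there are infinitely many squarefree integers $D$ such that $E_1^{(D)},\dots,E_n^{(D)}$ all have positive rank. In particular, $X(\Q)$ is Zariski dense in $X$.
\end{theorem}

More general statements appear in \S\ref{S:results}.

\begin{remark}\
\begin{enumerate}
\item Nothing is assumed about the conductors, torsion subgroups or $j$-invariants of the curves.
\item One cannot simply look for a twist in which every root number is $-1$. There are sets of four curves such that, for every $D$, exactly two of the twists have root number $+1$; see Example~\ref{E:balanced}. For these curves the theorem produces two twists of rank at least $2$ at once.
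\item The hypothesis on Tate-Shafarevich groups enters only through the parity conjecture, which follows from it~\cite{Monsky,DD10}. We do not know how to remove it, or whether the theorem holds for $n=6$.
\end{enumerate}
\end{remark}

\subsection{Twists of order $k$}
\label{ss:twists}
Let $k\in\{2,3,4,6\}$. We write elliptic curves over $\Q$ as
\[
E\colon\ y^2=x^3+ax+b,\qquad a,b\in\Z.
\]
Every curve is of \defi{type} $2$. The curve $E$ is of type $4$ if $b=0$, and of types $3$ and $6$ if $a=0$. If $E$ has type $k$, then the group scheme $\mu_k$ acts on $E$, and the \defi{twist of order $k$} of $E$ by $D\in\Q^\times$ is
\begin{equation}
\label{eq:twist}
E^{(D)}\colon\ y^2=x^3+aD^{4/k}x+bD^{6/k}.
\end{equation}
Its isomorphism class depends only on $D$ modulo $k$-th powers. The value of $k$ will be clear from the context.

Our starting point is that, outside a fixed finite set $S$ of primes, the local root numbers of $E_i^{(D)}$ do not depend on $i$. Once the classes of $D$ at the primes of $S$ are fixed, the curves therefore fall into two groups whose root numbers are always opposite. We construct rational points on the twists of the smaller group, while keeping enough freedom to give the larger group root number $-1$.

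For $k>2$ this freedom comes from a squarefree sieve. For $k=2$ we let $D$ run through the values of a function on an auxiliary elliptic curve of positive rank, and we control those values at $S\cup\{\infty\}$ using the group law. In the two cases excluded by Kuwata and Wang, the auxiliary curve is itself found by a root number argument.

\subsection*{Outline of the paper}
The theorems are stated and compared with earlier work in \S\ref{S:results}. In \S\ref{S:root} we factor the root number of a twist and isolate the property, called flexibility, that the smaller group must have. Section~\ref{S:sieve} contains the sieve lemma. Flexibility is proved for $k=3,4,6$ in \S\ref{S:higher} and for $k=2$ in \S\ref{S:quadratic}. The theorems are deduced in \S\ref{S:proofs}, and \S\ref{S:examples} shows where the method stops.

\section{Main results}
\label{S:results}

Put $\nu_2=\nu_3=2$ and $\nu_4=\nu_6=3$. A \defi{local condition} $(S,\delta)$ consists of a finite set $S$ of primes and elements $\delta_p\in\Q_p^\times$ for $p\in S$. We say that $D\in\Q^\times$ \defi{satisfies} it if $D\in\delta_p\Q_p^{\times k}$ for all $p\in S$.

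\subsection{Positive rank under local conditions}

\begin{theorem}
\label{T:main}
Let $k\in\{2,3,4,6\}$, let $E_1,\dots,E_n$ be elliptic curves of type $k$ over $\Q$, and let $(S,\delta)$ be a local condition. Assume that every elliptic curve over $\Q$ has finite Tate-Shafarevich group. Then there are infinitely many $D\in\Q^\times/\Q^{\times k}$ that satisfy $(S,\delta)$ and for which at least
\[
\min\bigl(n,\ \lceil n/2\rceil+\nu_k\bigr)
\]
of the curves $E_1^{(D)},\dots,E_n^{(D)}$ have positive rank. This number equals $n$ when $n\le 2\nu_k+1$.
\end{theorem}

\begin{corollary}
\label{C:dense}
Under the hypotheses of Theorem~\ref{T:main}, suppose that $n\le5$ if $k\in\{2,3\}$ and that $n\le7$ if $k\in\{4,6\}$. Then the quotient $(E_1\times\cdots\times E_n)/\mu_k$ by the diagonal action has a Zariski dense set of rational points.
\end{corollary}

Theorem~\ref{T:sample} is the case $k=2$. The case $k=3$ shows, under the same hypothesis, that for any nonzero rational numbers $c_1,\dots,c_5$ there are infinitely many cubefree $D$ such that each $c_iD$ is a sum of two rational cubes.

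\subsection{Simultaneous vanishing}
The next statement is unconditional.

\begin{theorem}
\label{T:vanishing}
Let $E_1,\dots,E_n$ be elliptic curves of type $k$ over $\Q$, with $n\le2\nu_k+1$. If $k=2$, suppose that at most one of them has $j$-invariant $0$ and at most one has $j$-invariant $1728$. Then every local condition is satisfied by infinitely many $D\in\Q^\times/\Q^{\times k}$ such that
\[
L\bigl(E_1^{(D)},1\bigr)=\cdots=L\bigl(E_n^{(D)},1\bigr)=0
\]
and such that each $E_i^{(D)}$ has infinite $\ell^\infty$-Selmer group for every prime $\ell$.
\end{theorem}

\subsection{Earlier work}
Quadratic twists of two curves were studied by Kuwata and Wang~\cite{KW}, and later by Wong~\cite{Wong} and Huang~\cite{Huang}, among others. Im proved that any four elliptic curves over a number field have infinitely many simultaneous quadratic twists of positive rank after a finite extension of that field~\cite{Im}. Holmes and Pannekoek relate the rational points of Kummer varieties to ranks of twists~\cite{HP}.

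For twists of higher order, Ulas found parametric families of positive rank for two curves when $k=3$, and for four curves when $k=4$ or $6$~\cite{Ulas}. See~\cite{JU,ASE} for variants. These results are unconditional. We use smaller families of the same kind, chosen so that the twisting parameter factors into forms that can be sieved.

A proof of Goldfeld's density conjecture for quadratic twists has recently been announced~\cite{OpenAI}. It gives simultaneous twists of rank one for any number of curves, provided that some twist makes all the root numbers negative. If there is no such twist, it implies instead that the integers $D$ of Theorem~\ref{T:sample} have density zero. It is in this second case that Theorem~\ref{T:sample} is new. We do not use~\cite{OpenAI}.

The idea of combining a constructed point with a prescribed root number is due to Gouv\^ea and Mazur~\cite{GM}, who treated a single curve. Rohrlich showed how the root number in a family of quadratic twists can depend on the sign of the twisting parameter~\cite{Rohrlich}. Our sieve is that of Gouv\^ea, Mazur and Greaves~\cite{GM,Greaves}, in the form given by V\'arilly-Alvarado, who used it to find fibers of opposite root number on isotrivial rational elliptic surfaces~\cite{VA}.

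\section{Root numbers of twists}
\label{S:root}

The root number of $E/\Q$ is $W(E)=-\prod_pW_p(E)$. Here $p$ runs over the primes, and $W_p(E)\in\{\pm1\}$ depends only on $E_{\Q_p}$. If $E$ has finite Tate-Shafarevich group, then $W(E)=(-1)^{\operatorname{rank}E(\Q)}$ by~\cite{Monsky,DD10}.

\subsection*{Notation}
We write $v_p$ for the $p$-adic valuation and $(\ ,\ )_v$ for the Hilbert symbol at a place $v$. We put
\[
\gamma_1=1,\qquad \gamma_2=\gamma_6=-1,\qquad \gamma_3=-3,\qquad \gamma_4=-2.
\]

\begin{proposition}
\label{P:local}
Let $E$ be an elliptic curve over $\Q_p$, with discriminant $\Delta$.
\begin{enumerate}
\item If $p\ge5$ and $E$ has potentially good reduction, then $W_p(E)=\leg{\gamma_e}{p}$, where $e=12/\gcd(v_p(\Delta),12)$.
\item If $E$ has multiplicative reduction, then $W_p(E)=-1$ exactly when the reduction is split.
\item $W_p(E)$ is a locally constant function of the Weierstrass coefficients of $E$.
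\end{enumerate}
\end{proposition}

Parts (1) and (2) are in~\cite[Propositions~2 and~3]{Rohrlich}, and part (3) is in~\cite[Proposition~3.3]{DD11}.

For a finite set $S$ of primes containing $2$ and $3$, and for $D\in\Q^\times$, define
\begin{equation}
\label{eq:Phi}
\Phi_{k,S}(D)=-\prod_{p\notin S}\leg{\gamma_{e(p)}}{p},\qquad e(p)=\frac{k}{\gcd(k,v_p(D))}.
\end{equation}
No elliptic curve appears in this definition.

\begin{lemma}
\label{L:factor}
Let $E$ be of type $k$, and suppose that $S$ contains $2$, $3$ and the primes dividing the discriminant of $E$. Then
\begin{equation}
\label{eq:factor}
W\bigl(E^{(D)}\bigr)=\Phi_{k,S}(D)\prod_{p\in S}W_p\bigl(E^{(D)}\bigr).
\end{equation}
The product over $S$ depends only on the classes of $D$ in $\Q_p^\times/\Q_p^{\times k}$ for $p\in S$. Moreover, for any finite $S$ containing $2$ and $3$,
\begin{equation}
\label{eq:Phi2}
\Phi_{2,S}(D)=-\sgn(D)\prod_{p\in S}(-1,D)_p.
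\end{equation}
\end{lemma}

\begin{proof}
The discriminant of~\eqref{eq:twist} is $D^{12/k}$ times that of $E$. For $p\notin S$ the twist has potentially good reduction, and the integer $e$ of Proposition~\ref{P:local}(1) equals $e(p)$. This gives~\eqref{eq:factor}. The second assertion holds because the class of $D$ in $\Q_p^\times/\Q_p^{\times k}$ determines $E^{(D)}$ over $\Q_p$. When $k=2$, the factor at $p$ in~\eqref{eq:Phi} is $(-1,D)_p$, so~\eqref{eq:Phi2} follows from Hilbert reciprocity.
\end{proof}

\begin{definition}
\label{D:flexible}
A finite collection of elliptic curves of type $k$ is \defi{$k$-flexible} if the following holds. For every local condition $(S,\delta)$ with $2,3\in S$ and every $\eta\in\{\pm1\}$, there is a $D\in\Q^\times$ such that
\begin{enumerate}
\item $D$ satisfies $(S,\delta)$,
\item $\Phi_{k,S}(D)=\eta$, and
\item $E^{(D)}$ has positive rank for every $E$ in the collection.
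\end{enumerate}
\end{definition}

\begin{remark}
\label{R:enlarge}
When checking flexibility we may enlarge $S$. Indeed, if we add a prime $p$ to $S$ and set $\delta_p=1$, then $e(p)=1$ for every $D$ satisfying the new condition, so $\Phi_{k,S}(D)$ is unchanged. A subcollection of a flexible collection is flexible. Finally, $2$-flexibility depends only on the isogeny classes of the curves, since quadratic twists of isogenous curves are isogenous.
\end{remark}

\section{Flipping signs with the squarefree sieve}
\label{S:sieve}

The following is a case of~\cite[Theorem~5.3 and Lemma~5.7]{VA}, which rest on~\cite{GM,Greaves}.

\begin{theorem}
\label{T:sieve}
Let $R\in\Z[s,t]$ be a primitive squarefree binary form whose irreducible factors have degree at most $6$. Let $M$ be a positive integer divisible by every prime $p\le\deg R$. Then every class in $(\Z/M\Z)^2$ contains infinitely many pairs $(s,t)$ of nonnegative integers such that $p^2\nmid R(s,t)$ for all primes $p\nmid M$.
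\end{theorem}

\begin{lemma}[Flipping]
\label{L:flip}
Let $G_1,\dots,G_m\in\Z[s,t]$ be pairwise nonproportional primitive irreducible forms of degree at most $6$. Suppose that $R=G_1\cdots G_m$ takes both signs on $\R^2$. Fix
\begin{itemize}
\item numbers $c_1,\dots,c_m\in\{-1,-2,-3\}$ and a sign $\eta$;
\item a finite set $S$ of primes containing $2$, $3$ and all primes $p\le\deg R$;
\item a positive integer $M$ whose prime factors lie in $S$;
\item a pair $(s_0,t_0)\in\Z^2$ with $R(s_0,t_0)\ne0$;
\item finitely many lines through the origin of $\R^2$.
\end{itemize}
Then there is a pair $(s,t)\equiv(s_0,t_0)\bmod M$, lying on none of these lines, such that $p^2\nmid R(s,t)$ for all $p\notin S$ and
\begin{equation}
\label{eq:flip}
\prod_{j=1}^m\ \prod_{\substack{p\notin S\\ p\mid G_j(s,t)}}\leg{c_j}{p}=\eta.
\end{equation}
\end{lemma}

\begin{proof}
Replace $M$ by a multiple whose prime factors are exactly the primes of $S$. Take it so large that $G_j(s,t)/G_j(s_0,t_0)\in\Q_p^{\times2}$ for all $j$ and all $p\in S$ whenever $(s,t)\equiv(s_0,t_0)\bmod M$.

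Suppose that $(s,t)$ lies in this class and that $p^2\nmid R(s,t)$ for all $p\notin S$. Then the left side of~\eqref{eq:flip} is $\prod_j\prod_{p\notin S}(c_j,G_j(s,t))_p$. Since every $c_j$ is negative, Hilbert reciprocity turns this into
\[
\sgn R(s,t)\cdot\prod_{j=1}^m\prod_{p\in S}\bigl(c_j,G_j(s_0,t_0)\bigr)_p.
\]
So~\eqref{eq:flip} is a condition on the sign of $R(s,t)$ alone.

Choose a nonempty open convex cone $U\subset\R^2$ that misses the given lines and on which $R$ has the required sign. Pick a primitive vector $\mathbf v\in U\cap\Z^2$ and complete it to a basis $\mathbf v,\mathbf w$ of $\Z^2$. After adding a large multiple of $\mathbf v$ to $\mathbf w$, we have $\mathbf w\in U$. Every nonzero combination $s'\mathbf v+t'\mathbf w$ with $s',t'\ge0$ then lies in $U$. Theorem~\ref{T:sieve}, applied to the form $R(s'\mathbf v+t'\mathbf w)$, supplies the required pair.
\end{proof}

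\section{Cubic, quartic and sextic twists}
\label{S:higher}

\begin{lemma}
\label{L:forms}
Let $k\in\{3,4,6\}$, and let $E_1,\dots,E_{\nu_k}$ be of type $k$. After a change of Weierstrass models, there is a nonzero form $G\in\Z[s,t]$ with the following properties.
\begin{enumerate}
\item Each nonconstant irreducible factor of $G$ has degree at most $4$ and multiplicity less than $k$, and $t$ divides $G$ exactly once.
\item Each twist $E_i^{(G)}$ has a point $(x_i,y_i)$ with coordinates in $\Z[s,t]$ such that $y_i^2/x_i^3$ is a nonconstant function of $s/t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $E_i$ as $y^2=x^3+\alpha_ix$ if $k=4$, and as $y^2=x^3+\alpha_i$ otherwise. After multiplying by twelfth powers, we may assume that the nonzero integers $\alpha_i$ are distinct.

Suppose first that $k=3$. Put $h=\alpha_1-\alpha_2$ and
\[
r_1=3s^2-ht^2,\qquad r_2=3s^2+ht^2,\qquad w=6st.
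\]
Then $3r_2^2-3r_1^2=hw^2$, so the form
\[
G=w(3r_i^2+\alpha_iw^2)=18st\bigl(9s^4+6(\alpha_1+\alpha_2)s^2t^2+h^2t^4\bigr)
\]
does not depend on $i$. Viewed as a quadratic form in $s^2$ and $t^2$, the last factor has nonzero outer coefficients and discriminant $144\alpha_1\alpha_2\ne0$. Hence $G$ has no repeated nonconstant factor. Taking the norm of $(r_i+w\sqrt{\alpha_i})^3$ shows that
\[
(x_i,y_i)=(r_i^2-\alpha_iw^2,\ r_i^3+3\alpha_ir_iw^2)
\]
lies on $y^2=x^3+\alpha_iG^2$. The function $y_i^2/x_i^3=1+\alpha_iG^2/x_i^3$ equals $1$ at $t=0$, but not identically.

Now let $k=4$ or $6$. For $\{i,j,l\}=\{1,2,3\}$ put
\[
r_i=(s-\alpha_it)^2-(\alpha_i-\alpha_j)(\alpha_i-\alpha_l)t^2,\qquad
w=-4t(s-\alpha_1t)(s-\alpha_2t)(s-\alpha_3t).
\]
These forms come from the classical duplication formula. We have
\[
r_i-r_j=2(\alpha_j-\alpha_i)\,t\,(s-\alpha_lt),\qquad r_i+r_j=2(s-\alpha_it)(s-\alpha_jt).
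\]
Thus $r_i^2-r_j^2=(\alpha_i-\alpha_j)w$, and the quartic form
\[
u=r_i^2-\alpha_iw
\]
does not depend on $i$. It is coprime to $w$, because $u(1,0)=1$ and $u(\alpha_i,1)=r_i(\alpha_i,1)^2\neq0$. So $-u/w$ defines a map $\PP^1\to\PP^1$ of degree $4$. Its fiber over $\alpha_i$ is cut out by $r_i^2$, and contributes at least $2$ to the degree of the ramification divisor. That degree is $6$ by Riemann-Hurwitz. The map is therefore unramified over $0$, which means that $u$ is squarefree.

We take
\[
\begin{array}{lll}
G=wu,&\quad (x_i,y_i)=(\alpha_iw,\ \alpha_iwr_i)&\quad\text{if }k=4,\\[2pt]
G=wu^2,&\quad (x_i,y_i)=(u,\ ur_i)&\quad\text{if }k=6.
\end{array}
\]
The relation $r_i^2=u+\alpha_iw$ shows that these points lie on $y^2=x^3+\alpha_iGx$ and $y^2=x^3+\alpha_iG$, respectively. The function $y_i^2/x_i^3$ is $1+u/(\alpha_iw)$ in the first case and $1+\alpha_iw/u$ in the second. Neither is constant.
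\end{proof}

\begin{proposition}
\label{P:higher}
For $k\in\{3,4,6\}$, every collection of at most $\nu_k$ curves of type $k$ is $k$-flexible.
\end{proposition}

\begin{proof}
We may suppose that there are exactly $\nu_k$ curves. Let $G$ be as in Lemma~\ref{L:forms}, and factor it as $G=c\prod_jG_j^{m_j}$, where $c\in\Z$ and the $G_j$ are pairwise nonproportional primitive irreducible forms. Let $(S,\delta)$ and $\eta$ be given. By Remark~\ref{R:enlarge}, we may assume that $S$ contains the primes dividing $c$ and the primes up to $\deg G$.

Write $G(1,t)=gt+O(t^2)$, with $g\neq0$. Choose a nonzero integer $t_0$ such that $gt_0$ satisfies $(S,\delta)$. After multiplying $t_0$ by $\prod_{p\in S}p^{kN}$ for large $N$, the number $G(1,t_0)$ satisfies $(S,\delta)$ too. So does $G(s,t)$ for all $(s,t)\equiv(1,t_0)\bmod M$, if $M$ is a high enough power of $\prod_{p\in S}p$.

Next we rule out torsion. For $D=G(s,t)\ne0$, the point $(x_i/D^{2/k},y_i/D^{3/k})$ lies on $E_i$ and has degree at most $k$ over $\Q$. By Northcott's theorem, $E_i$ has only finitely many torsion points of degree at most $k$. The rescaling preserves $y_i^2/x_i^3$. So by Lemma~\ref{L:forms}(2), the points $(x_i,y_i)$ have infinite order whenever $(s,t)$ avoids finitely many lines through the origin.

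The form $R=\prod_jG_j$ changes sign across the line $t=0$. Put $e_j=k/\gcd(k,m_j)$. Since $e_j>1$, the number $c_j=\gamma_{e_j}$ lies in $\{-1,-2,-3\}$. If $p^2\nmid R(s,t)$ for all $p\notin S$, then $-\Phi_{k,S}(G(s,t))$ is the left side of~\eqref{eq:flip}. Lemma~\ref{L:flip}, with the sign $-\eta$, now gives a value $D=G(s,t)$ with the three properties of Definition~\ref{D:flexible}.
\end{proof}

\section{Quadratic twists of two curves}
\label{S:quadratic}

In this section we consider two curves
\[
E\colon y^2=f(x)=x^3+ax+b,\qquad E'\colon y^2=g(z)=z^3+a'z+b',
\]
and we use the model $Dy^2=f(x)$ for the quadratic twist $E^{(D)}$. Our aim is the following.

\begin{proposition}
\label{P:pairs}
The pair $E,E'$ is $2$-flexible in each of these cases:
\begin{enumerate}
\item $(a,a')\ne(0,0)$ and $(b,b')\ne(0,0)$;
\item every elliptic curve over $\Q$ has finite Tate-Shafarevich group.
\end{enumerate}
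\end{proposition}

\subsection{Square classes along an elliptic curve}

\begin{lemma}
\label{L:classes}
Let $(C,O)$ be an elliptic curve of positive rank over $\Q$, and let $\varphi\in\Q(C)^\times$ have odd order at $O$. Let $S$ be a finite set of primes, and choose $\delta_v\in\Q_v^\times$ for $v\in S\cup\{\infty\}$. Then infinitely many $P\in C(\Q)$ satisfy
\[
\varphi(P)\in\delta_v\Q_v^{\times2}\qquad\text{for all }v\in S\cup\{\infty\}.
\]
\end{lemma}

\begin{proof}
Let $\tau=-x/y$ be the usual parameter at $O$ on an integral Weierstrass model of $C$. Write $\varphi=\tau^r\psi$, where $r$ is odd and $c=\psi(O)\in\Q^\times$. For each $v$ there is a neighborhood $U_v$ of $O$ in $C(\Q_v)$ such that
\[
\varphi(P)\in c\,\tau(P)\,\Q_v^{\times2}\qquad\text{for all }P\in U_v\setminus\{O\}.
\]

For $p\in S$, let $V_p$ be the group of points in the kernel of reduction with $\tau(P)\in p^N\Z_p$. It has finite index in $C(\Q_p)$. The formal logarithm is a series $\tau+O(\tau^2)$, and it defines a homomorphism $\log\colon V_p\to\Q_p$~\cite[Chapter~IV]{Silverman}. Take $N$ so large that $V_p\subset U_p$ and that $\log(P)/\tau(P)\in\Q_p^{\times2}$ for all $P\in V_p\setminus\{O\}$.

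A suitable multiple $P_0$ of a point of infinite order lies in every $V_p$ and in the identity component $C(\R)^0$. Since $\log(mP_0)=m\log(P_0)$, we obtain
\[
\varphi(mP_0)\in m\,c\,\tau(P_0)\,\Q_p^{\times2}\qquad\text{for all }m\ne0\text{ and }p\in S.
\]
By the Chinese remainder theorem, the conditions at the primes of $S$ hold for all $m$ in some arithmetic progression. The corresponding points $mP_0$ are dense in the circle $C(\R)^0$. So infinitely many of them lie in $U_\infty$ and give $c\,\tau$ the sign of $\delta_\infty$.
\end{proof}

Define a \defi{link} between $E$ and $E'$ to be an elliptic curve $(C,O)$ over $\Q$, together with nonconstant functions $x,z\in\Q(C)$, such that $f(x)g(z)$ is a square in $\Q(C)$ and $f(x)$ has odd order at $O$. The last condition holds if $x$ has a simple pole at $O$.

\begin{corollary}
\label{C:link}
If $E$ and $E'$ have a link of positive rank, then they form a $2$-flexible pair.
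\end{corollary}

\begin{proof}
Let $(S,\delta)$ and $\eta$ be given. For $D$ satisfying $(S,\delta)$, formula~\eqref{eq:Phi2} shows that the equation $\Phi_{2,S}(D)=\eta$ amounts to prescribing the sign of $D$. Apply Lemma~\ref{L:classes} to $\varphi=f(x)$. It gives infinitely many $P\in C(\Q)$ for which $D=f(x(P))$ has properties (1) and (2) of Definition~\ref{D:flexible}.

Write $f(x)g(z)=\theta^2$ with $\theta\in\Q(C)$. For all but finitely many of these $P$, we have points
\[
(x(P),1)\in E^{(D)}(\Q),\qquad (z(P),\theta(P)/D)\in E'^{(D)}(\Q).
\]
If the first has finite order, then $x(P)$ is the abscissa of a torsion point of $E$ of degree at most $2$. There are finitely many such torsion points, and $x$ is nonconstant, so this happens for only finitely many $P$. The same argument applies to the second point.
\end{proof}

\subsection{The general pair}
Here we use the pencil of cubics employed by Kuwata and Wang~\cite{KW}. We include a proof that it has a section of infinite order.

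\begin{proof}[Proof of Proposition~\ref{P:pairs}(1)]
After exchanging the curves, we may assume that $a'\ne0$. Let $C_u$ be the projective plane cubic with affine equation
\[
X^3+aX+b=Z^3+a'u^4Z+b'u^6 .
\]
It meets the line at infinity transversally in three points, one of which is $O=[1:1:0]$. For $u\ne0$ put $x=X$ and $z=Z/u^2$, so that the equation reads $f(x)=u^6g(z)$. At a singular point, $x$ and $z$ would be critical points of $f$ and $g$. The critical values of $g$ are nonzero, so $C_u$ is smooth for all but finitely many $u$. The function $x$ has a simple pole at $O$. Hence $(C_u,O)$ is a link for all but finitely many $u\in\Q$.

The line $X=Z$ meets $C_u$ in the further point
\[
Q_u=[\,b'u^6-b:b'u^6-b:a-a'u^4\,],
\]
which differs from $O$ for generic $u$. There is a $u_0\in\CC$ with
\[
a'u_0^4=a\qquad\text{and}\qquad b'u_0^6\ne b.
\]
Indeed, if $a=0$ then $b\neq0$, and we take $u_0=0$. If $a\ne0$, then $u^6$ takes two opposite nonzero values on the roots of $a'u^4=a$, and one of them works because $(b,b')\neq(0,0)$. Note that $Q_{u_0}=O$.

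The cubic $C_{u_0}$ is integral. Otherwise it would contain a line, and that line would be the tangent at one of the three points at infinity. These tangents are the lines $X=\zeta Z$ with $\zeta^3=1$. They all pass through $(0,0)$, which is not on $C_{u_0}$.

Over $\CC[[u-u_0]]$, our family thus has geometrically integral fibers and a section $O$ in its smooth locus, so it is isomorphic to a Weierstrass model. The section $Q_u$ is a nonzero element of the kernel of reduction. This kernel is the group of points of a formal group in residue characteristic zero, and so is torsion-free. Hence $Q_u$ has infinite order on the generic fiber. In particular, it has order at most $12$ for only finitely many $u$. By Mazur's theorem~\cite{Mazur}, it has infinite order for all but finitely many $u\in\Q$. Now apply Corollary~\ref{C:link}.
\end{proof}

For Proposition~\ref{P:pairs}(2), it remains to treat the cases $a=a'=0$ and $b=b'=0$. For the rest of this section we assume that Tate-Shafarevich groups are finite, so that root number $-1$ implies positive rank.

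\subsection{Two curves with $j=0$}
Suppose that $a=a'=0$. The curve $E'$ is $3$-isogenous to $y^2=z^3-27b'$, so by Remark~\ref{R:enlarge} we may assume that $bb'>0$. Then the form
\[
G=bs^6-b't^6
\]
takes both signs and has no repeated nonconstant factor. For integers $s,t$ with $st\,G(s,t)\ne0$, consider
\[
C\colon\ Z^3-X^3=G(s,t),\qquad O=[1:1:0].
\]
The functions $x=X/s^2$ and $z=Z/t^2$ satisfy $s^6f(x)=t^6g(z)$, and $x$ has a simple pole at $O$. So $C$ is a link.

The curve $C$ is isomorphic to $y^2=x^3-432\,G(s,t)^2$, which is the cubic twist of $y^2=x^3-432$ by $G(s,t)$. Let $T$ be the set of primes dividing $30bb'$. By Lemma~\ref{L:factor},
\[
W(C)=\Phi_{3,T}(G(s,t))\prod_{p\in T}W_p(C).
\]
If $M$ is a high power of $\prod_{p\in T}p$, then the product over $T$ is constant on the class $(s,t)\equiv(1,0)\bmod M$. Apply Lemma~\ref{L:flip} to the irreducible factors of $G$, with all $c_j=-3$, avoiding the coordinate axes. It shows that $\Phi_{3,T}(G(s,t))$ takes both values on this class. So some link $C$ has root number $-1$, and Corollary~\ref{C:link} applies.

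\subsection{Two curves with $j=1728$}
Suppose that $b=b'=0$. The links we use now have many primes of multiplicative reduction, and we cannot control their root numbers individually. Instead we control the product of two of them.

For integers $s,t$, put $A=as^4$ and $B=a't^4$, and suppose that $AB(A-B)\ne0$. Let $C$ be the smooth projective model of
\[
\omega^2=(\xi^2+A)(\xi^2+B),
\]
and let $O$ be one of its two rational points at infinity. The functions $x=\xi/s^2$ and $z=\xi/t^2$ have simple poles at $O$, and
\[
f(x)g(z)=\frac{\xi(\xi^2+A)}{s^6}\cdot\frac{\xi(\xi^2+B)}{t^6}=\left(\frac{\xi\omega}{s^3t^3}\right)^2.
\]
So $C$ is a link between $E$ and $E'$. The map $(\xi,\omega)\mapsto(\xi^2,\xi\omega)$ shows that $C$ is isogenous to
\[
J^+\colon\ Y^2=X(X+A)(X+B).
\]

The curves $E$ and $E'$ are $2$-isogenous to $y^2=x^3-4ax$ and $y^2=z^3-4a'z$. The same construction gives a link between these two curves. It is isogenous to $Y^2=X(X-4A)(X-4B)$, and hence to
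\[
J^-\colon\ Y^2=X(X-A)(X-B),
\]
the quadratic twist of $J^+$ by $-1$. By Corollary~\ref{C:link} and Remark~\ref{R:enlarge}, it suffices that one of $J^+$ and $J^-$ have positive rank. So it suffices to find $(s,t)$ with $W(J^+)W(J^-)=-1$.

Let $T$ be the set of primes dividing $30aa'$, and put
\[
G=st(as^4-a't^4).
\]
Suppose that $p^2\nmid G(s,t)$ for all $p\notin T$, and consider a prime $p\notin T$. If $p\nmid G(s,t)$, then $J^+$ and $J^-$ have good reduction at $p$. If $p\mid G(s,t)$, then $p$ divides exactly one of $A$, $B$ and $A-B$, so both curves have multiplicative reduction. Twisting by $-1$ exchanges split and nonsplit reduction exactly when $p\equiv3\bmod4$. By Proposition~\ref{P:local},
\[
W(J^+)W(J^-)=\prod_{p\in T}W_p(J^+)W_p(J^-)\cdot\prod_{\substack{p\notin T\\ p\mid G(s,t)}}\leg{-1}{p}.
\]

Fix $(s_0,t_0)\in\Z^2$ with $G(s_0,t_0)\ne0$. By Proposition~\ref{P:local}(3), the first product is constant on the class of $(s_0,t_0)$ modulo a high power of $\prod_{p\in T}p$. The form $G$ has no repeated nonconstant factor, and it takes both signs because it is odd in $s$. Lemma~\ref{L:flip}, with all $c_j=-1$, shows that the second product takes both values on this class. This completes the proof of Proposition~\ref{P:pairs}.\qed

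\section{Proof of Theorems~\ref{T:main} and~\ref{T:vanishing}}
\label{S:proofs}

Both theorems follow from one lemma.

\begin{lemma}
\label{L:majority}
Let $E_1,\dots,E_n$ be of type $k$, and suppose that every subcollection with at most $\nu$ members is $k$-flexible. Then every local condition is satisfied by infinitely many $D\in\Q^\times/\Q^{\times k}$ with the following property: for at least $\min(n,\lceil n/2\rceil+\nu)$ indices $i$, the curve $E_i^{(D)}$ has positive rank or root number $-1$.
\end{lemma}

\begin{proof}
Extend the given condition to a condition $(S,\delta)$ in which $S$ contains $2$, $3$ and the primes dividing the discriminants of the $E_i$. By Lemma~\ref{L:factor}, there are signs $\epsilon_1,\dots,\epsilon_n$ such that
\[
W\bigl(E_i^{(D)}\bigr)=\epsilon_i\,\Phi_{k,S}(D)
\]
for every $D$ satisfying $(S,\delta)$. For some sign $\epsilon$, the set $I=\{i:\epsilon_i=\epsilon\}$ has at least $\lceil n/2\rceil$ elements. Choose a set $I'$ of $\min(\nu,n-|I|)$ indices outside $I$.

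The curves indexed by $I'$ form a flexible collection. So there is a $D$ satisfying $(S,\delta)$, with $\Phi_{k,S}(D)=-\epsilon$, such that $E_i^{(D)}$ has positive rank for all $i\in I'$. For $i\in I$ we have $W(E_i^{(D)})=-1$. Thus $D$ has the stated property.

We have found one $D$ for every local condition. For any prime $q\notin S$, we may add $q$ to $S$ with $\delta_q=q$, and obtain a solution with $v_q(D)\equiv1\bmod k$. As $q$ varies, these solutions represent infinitely many classes modulo $k$-th powers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Propositions~\ref{P:higher} and~\ref{P:pairs}(2), Lemma~\ref{L:majority} applies with $\nu=\nu_k$. Under our hypothesis, a curve with root number $-1$ has odd rank.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:dense}]
Choose $D$ such that every $E_i^{(D)}$ has positive rank. The rational points of $\prod_iE_i^{(D)}$ are then Zariski dense. This product is the twist of $\prod_iE_i$ by a $\mu_k$-torsor, so it maps onto $(\prod_iE_i)/\mu_k$ over $\Q$.
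\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:vanishing}]
When $k=2$, the hypothesis on $j$-invariants says that any two of the curves satisfy Proposition~\ref{P:pairs}(1). A single curve is $2$-flexible as well, because it can be paired with any curve whose $j$-invariant is not $0$ or $1728$. When $k>2$ we use Proposition~\ref{P:higher}. So Lemma~\ref{L:majority} applies unconditionally, and gives infinitely many $D$ for which each $E_i^{(D)}$ has positive rank or root number $-1$.

If the rank is positive, then the Selmer groups are infinite. The central value vanishes because an elliptic curve over $\Q$ with $L(E,1)\ne0$ has rank zero~\cite{Kolyvagin,Kato,BCDT}. If the root number is $-1$, then the central value vanishes by the functional equation, and every $\ell^\infty$-Selmer group has odd corank by~\cite[Theorem~1.4]{DD10}.
\end{proof}

\section{Collections with balanced root numbers}
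\label{S:examples}

The pigeonhole step in Lemma~\ref{L:majority} cannot be improved for quadratic twists.

\begin{example}
\label{E:balanced}
Let $E_1,\dots,E_r$ be any elliptic curves over $\Q$, and let $S$ contain $2$, $3$ and the primes dividing their discriminants. Choose a negative integer $d$ that is a square in $\Q_p$ for all $p\in S$. By~\eqref{eq:factor} and~\eqref{eq:Phi2},
\[
W\bigl(E_i^{(dD)}\bigr)=-W\bigl(E_i^{(D)}\bigr)\qquad\text{for all }D\in\Q^\times.
\]
So every quadratic twist of the $2r$ curves $E_1,E_1^{(d)},\dots,E_r,E_r^{(d)}$ has exactly $r$ members with root number $+1$.

For instance, take $y^2=x^3-x$ and $y^2=x^3+1$, together with their twists by $d=-23$. For every $D$ given by Theorem~\ref{T:sample}, two of these four twists have even rank at least $2$.
\end{example}

\begin{remark}
Taking $r=3$ shows what an extension of Theorem~\ref{T:sample} to six curves would require: points of infinite order on three twists that all have root number $+1$. The parity conjecture, applied to those twists, does not provide such points. By Lemma~\ref{L:majority}, it would be enough to prove that every triple of elliptic curves is $2$-flexible, and this would give the theorem for $n\le7$.
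\end{remark}

\begin{thebibliography}{BCDT01}

\bibitem[ASE25]{ASE}
B.~M. Amir, M.~Sadek and N.~El-Sissi, \emph{Families of twists of tuples of hyperelliptic curves}, arXiv:2511.07131.

\bibitem[BCDT01]{BCDT}
C.~Breuil, B.~Conrad, F.~Diamond and R.~Taylor, \emph{On the modularity of elliptic curves over $\Q$: wild $3$-adic exercises}, J. Amer. Math. Soc. \textbf{14} (2001), 843--939.

\bibitem[DD10]{DD10}
T.~Dokchitser and V.~Dokchitser, \emph{On the Birch--Swinnerton-Dyer quotients modulo squares}, Ann. of Math. (2) \textbf{172} (2010), 567--596.

\bibitem[DD11]{DD11}
T.~Dokchitser and V.~Dokchitser, \emph{Root numbers and parity of ranks of elliptic curves}, J. Reine Angew. Math. \textbf{658} (2011), 39--64.

\bibitem[GM91]{GM}
F.~Gouv\^ea and B.~Mazur, \emph{The square-free sieve and the rank of elliptic curves}, J. Amer. Math. Soc. \textbf{4} (1991), 1--23.

\bibitem[Gre92]{Greaves}
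G.~Greaves, \emph{Power-free values of binary forms}, Quart. J. Math. Oxford (2) \textbf{43} (1992), 45--65.

\bibitem[HP14]{HP}
D.~Holmes and R.~Pannekoek, \emph{The Brauer-Manin obstruction on Kummer varieties and ranks of twists of abelian varieties}, arXiv:1404.3641.

\bibitem[Hua18]{Huang}
Z.~Huang, \emph{Rational points on elliptic K3 surfaces of quadratic twist type}, arXiv:1806.07869.

\bibitem[Im13]{Im}
B.-H. Im, \emph{Positive rank quadratic twists of four elliptic curves}, J. Number Theory \textbf{133} (2013), 492--500.

\bibitem[JU14]{JU}
T.~J\c{e}drzejak and M.~Ulas, \emph{Variations on twists of tuples of hyperelliptic curves and related results}, arXiv:1401.0602.

\bibitem[Kat04]{Kato}
K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem[Kol90]{Kolyvagin}
V.~A. Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift, Vol.~II, Birkh\"auser, 1990, 435--483.

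\bibitem[KW93]{KW}
M.~Kuwata and L.~Wang, \emph{Topology of rational points on isotrivial elliptic surfaces}, Internat. Math. Res. Notices (1993), no.~4, 113--123.

\bibitem[Maz77]{Mazur}
B.~Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES \textbf{47} (1977), 33--186.

\bibitem[Mon96]{Monsky}
P.~Monsky, \emph{Generalizing the Birch-Stephens theorem. I. Modular curves}, Math. Z. \textbf{221} (1996), 415--420.

\bibitem[Ope26]{OpenAI}
OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, 2026, \url{github.com/openai/math}.

\bibitem[Roh93]{Rohrlich}
D.~E. Rohrlich, \emph{Variation of the root number in families of elliptic curves}, Compositio Math. \textbf{87} (1993), 119--151.

\bibitem[Sil09]{Silverman}
J.~H. Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Graduate Texts in Mathematics 106, Springer, 2009.

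\bibitem[Ula10]{Ulas}
M.~Ulas, \emph{A note on higher twists of elliptic curves}, Glasg. Math. J. \textbf{52} (2010), 371--381.

\bibitem[VA11]{VA}
A.~V\'arilly-Alvarado, \emph{Density of rational points on isotrivial rational elliptic surfaces}, Algebra Number Theory \textbf{5} (2011), 659--690. Statement numbers refer to the arXiv version.

\bibitem[Won06]{Wong}
S.~Wong, \emph{Quadratic twists of pairs of elliptic curves}, arXiv:math/0606405.

\end{thebibliography}

\end{document}
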